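\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\M}{\mathrm{M}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\IN}{IN}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Sharp log-concavity for $h$-vectors of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

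\begin{abstract}
Ardila, Denham, and Huh proved that the $h$-vector of the broken circuit complex of a matroid is log-concave. We prove the stronger inequality
\[
h_k^2-h_{k-1}h_{k+1}\ \ge\ \tfrac1k\, h_{k-1}\max\{h_{k+1}-h_k,\,0\},
\]
which is attained by uniform matroids for every $k$. We determine all cases of equality, both in this inequality and in theirs. The same inequality holds for the independence complex. It replaces a stronger conjecture of Brylawski, which we observe to be false. The proof is an induction by deletion and contraction. It uses no Hodge theory, and it contains a short new proof of log-concavity itself.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Face numbers of matroids}

Let $\M$ be a matroid of rank $r$ on a set $E$ with $n$ elements; our terminology is that of \cite{Oxley}. Once $E$ is ordered, a \emph{broken circuit} is a circuit with its least element removed. Two simplicial complexes on $E$ concern us:
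\begin{itemize}\itemsep 3pt
\item the \emph{independence complex} $\IN(\M)$, whose faces contain no circuit;
\item for loopless $\M$, the \emph{broken circuit complex} $\BC(\M)$, whose faces contain no broken circuit.
\end{itemize}
In both, every facet has $r$ elements. If $f_k$ counts the faces with $k$ elements, the \emph{$h$-polynomial} of the complex is
\begin{equation}\label{eq:fh}
H(z)=\sum_k h_kz^k=\sum_k f_kz^k(1-z)^{r-k}.
\end{equation}
The two $h$-vectors are read off from the Tutte polynomial \cite{Bjorner}:
\[
\sum_k h_k(\BC(\M))\,q^{r-k}=T_\M(q,0),\qquad \sum_k h_k(\IN(\M))\,q^{r-k}=T_\M(q,1).
\]
The second is a special case of the first. Indeed, $\IN(\M)$ has the same $h$-vector as the broken circuit complex of the free coextension of $\M$, a loopless matroid of rank $r+1$ on $n+1$ elements \cite[Theorem 4.2]{Bry77}. Unless we say otherwise, $h_k=h_k(\M)$ and $H_\M(z)$ refer to $\BC(\M)$.

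The main theorem of Ardila, Denham, and Huh \cite{ADH} states that
\[
D_k:=h_k^2-h_{k-1}h_{k+1}\ \ge\ 0
\]
for every matroid and every $k$. It settled conjectures of Brylawski \cite{Bry82} and Dawson \cite{Dawson}, and it implies the log-concavity of the characteristic polynomial \cite{AHK}. In this paper we ask how small $D_k$ can be, and when it vanishes.

\subsection{Inequalities for $h$-vectors}

\begin{theorem}\label{thm:main}
Let $\M$ be a loopless matroid of rank $r\ge1$, and let $k\ge1$.
\begin{enumerate}\itemsep 5pt
\item If $h_{k+1}\ge h_k$, then
$\displaystyle\ h_k^2-h_{k-1}h_{k+1}\ \ge\ \frac{h_{k-1}\,(h_{k+1}-h_k)}{k}$.
\item If $h_{k+1}\le h_k$, then
$\displaystyle\ h_k^2-h_{k-1}h_{k+1}\ \ge\ \frac{(h_k-h_{k+1})^2}{r(r+1)}$.
\end{enumerate}
The same holds for the independence complex of any matroid, with $r+1$ in place of $r$.
\end{theorem}

To interpret the first part, define the \emph{effective corank}
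\[
c_k=\frac{k\,h_k}{h_{k-1}}-(k-1),\qquad\text{for $k\ge1$ with $h_{k-1}>0$.}
\]
A uniform matroid of corank $c\ge 1$ has $h_k=\binom{c+k-1}{k}$ and $c_k=c$ for all $1\le k<r$. For any matroid with $h_k>0$,
\begin{equation}\label{eq:cdiff}
(c_k-c_{k+1})\,h_k=\frac{kD_k}{h_{k-1}}-(h_{k+1}-h_k).
\end{equation}
Hence Theorem \ref{thm:main} shows that \emph{the effective corank never increases}:
\begin{equation}\label{eq:mono}
n-r\ \ge\ h_1=c_1\ \ge\ c_2\ \ge\ c_3\ \ge\ \cdots.
\end{equation}
In particular, part (1) is attained for every $k$ and every positive integer value of $c_k$.

We can also list all cases of equality. Simplification does not change the numbers $h_k$, so it is enough to treat simple matroids. Consider the hypergraph on $E$ whose edges are the circuits with at most $k+2$ elements. We call its connected components, isolated vertices included, the \emph{$k$-blocks} of $\M$.

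\begin{theorem}\label{thm:equality}
Let $\M$ be a simple matroid of rank $r$, and let $k\ge1$ satisfy $h_k>0$.
\begin{enumerate}\itemsep 5pt
\item The following are equivalent:
\begin{enumerate}
\item $h_k^2=h_{k-1}h_{k+1}$;
\item $h_{k-1}=h_k=h_{k+1}$;
\item the $k$-blocks $E_1,\dots,E_m$ satisfy $\rk E_1+\dots+\rk E_m=r+1<k+m$.
\end{enumerate}
\item If $h_{k+1}>h_k$, then equality holds in Theorem \ref{thm:main}(1) if and only if every circuit of $\M$ has at least $k+3$ elements.
\end{enumerate}
\end{theorem}

\begin{example}\label{ex:bry}
Brylawski \cite{Bry82} further conjectured that $h_k/b_k$ is log-concave for certain binomial coefficients $b_k$. In the form recorded in \cite[Section 1.3]{ADH}, they are $b_k=\binom{n-1-k}{n-r-1}$. One may also read the conjecture with $b_k=\binom{n-r+k-1}{k}$, the $h$-vector of the uniform matroid. Both versions are false. The graph made of a triangle and a pentagon sharing an edge has $n=7$, $r=5$, and
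\[
H_\M(z)=(1+z)(1+z+z^2+z^3)=1+2z+2z^2+2z^3+z^4 .
\]
Here $b_k=6-k$ or $b_k=k+1$, and $h_k/b_k$ fails to be log-concave at $k=2$. What is true, by \eqref{eq:mono}, is that $h_k/\binom{c+k-1}{k}$ is unimodal for every real $c>0$.
\end{example}

Monotonicity of the effective corank passes to $f$-vectors.

\begin{corollary}\label{cor:f}
The $f$-vectors of $\BC(\M)$ and $\IN(\M)$ satisfy
\[
(k+1)\frac{f_{k+1}}{f_k}\ \le\ k\,\frac{f_k}{f_{k-1}}-1\qquad\text{for $1\le k<r$.}
\]
In particular, $f_k/\binom nk$ is log-concave.
\end{corollary}

The last assertion is known. For $\IN(\M)$ it is the strong Mason conjecture, proved in \cite{ALOV,BH}. For $\BC(\M)$ it is another conjecture of Brylawski, recently proved by Dong, Liu, and Mao \cite{DLM}. We include the corollary to show that Theorem \ref{thm:main} implies both results.

\medskip
\noindent\textbf{Previous work.}
Huh \cite{Huh15} proved $D_k\ge0$ for matroids representable in characteristic zero. The general case is the theorem of \cite{ADH}. Berget, Eur, Spink, and Tseng \cite{BEST} gave another proof, as a specialization of a log-concavity theorem for the whole Tutte polynomial. We know of no earlier strict or quantitative form of $D_k\geq 0$ for broken circuit complexes.

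The closest earlier result is due to Berget, Spink, and Tseng \cite{BST}. For the \emph{independence} complex of a matroid of corank $n-r\ge2$, they proved
\begin{equation}\label{eq:BST}
h_k^2-h_{k-1}h_{k+1}\ \ge\ \frac{(h_k-h_{k-1})(h_{k+1}-h_k)}{n-r-1},
\end{equation}
and they deduced the equivalence of (a) and (b) in Theorem \ref{thm:equality} for that complex. Our bound compares with theirs as follows.
\begin{itemize}\itemsep 3pt
\item Where the $h$-vector increases, the right-hand side of \eqref{eq:BST} is $(c_k-1)/(n-r-1)$ times that of Theorem \ref{thm:main}(1), and this factor is at most $1$ by \eqref{eq:mono}. In this range we therefore strengthen \eqref{eq:BST}, remove its dependence on the corank, and extend it to broken circuit complexes.
\item Where the $h$-vector decreases, we do not recover \eqref{eq:BST}, and in fact \eqref{eq:BST} is false there for broken circuit complexes. The graph $K_{2,3}$ has corank $2$ and $h$-vector $(1,2,3,1,0)$, which violates it at $k=3$.
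\end{itemize}

We do not expect Theorem \ref{thm:main}(2) to be sharp, and we have not been able to prove the following two-sided form of part (1). It would be attained, for each $k\ge2$, by the direct sum of two circuits with $k+1$ elements.

\begin{conjecture}
For every matroid and every $k\ge1$, we have $kD_k\ge h_{k-1}\,|h_{k+1}-h_k|$.
\end{conjecture}

\subsection{An index theorem by deletion and contraction}

In Section \ref{sec:form} we define a real vector space $V_E$, two vectors $\gamma,\delta\in V_E$, and a linear function $t$ with $t(\gamma)=0$ and $t(\delta)=1$. For each $k$, the matroid $\M$ gives an explicit symmetric bilinear form $Q_k$ on $V_E$ with
\[
Q_k(\gamma,\gamma)=h_{k-1},\qquad Q_k(\gamma,\delta)=h_k,\qquad Q_k(\delta,\delta)=h_{k+1}.
\]
The Hodge index theorem for $Q_k$ is the statement that $Q_k$ is negative semidefinite on the orthogonal complement of $\gamma$. We prove it with an additional term. Write $a^+=\max\{a,0\}$.

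\begin{theorem}\label{thm:index}
Let $k\ge1$ and $h_{k-1}>0$. If $\xi\in V_E$ satisfies $Q_k(\xi,\gamma)=0$, then
\[
Q_k(\xi,\xi)\ \le\ -\frac{(h_{k+1}-h_k)^+}{k}\ t(\xi)^2 .
\]
\end{theorem}

The form $Q_k$ is modeled on the intersection form of the conormal fan of \cite{ADH}. Its coefficients are the products of beta invariants that weight the Chern--Schwartz--MacPherson cycles of L\'opez de Medrano, Rinc\'on, and Shaw \cite{LRS}. Two steps of our argument have known counterparts. Proposition \ref{prop:dc} corresponds to the deletion-contraction formula of \cite{LRS}, and Lemma \ref{lem:exceptional} to the degree-one part of the semi-small decomposition of \cite{BHMPW}. We prove both directly.

The main new step is the gluing identity of Proposition \ref{prop:glue}, which imitates the degeneration of a surface into two components meeting along a curve. It writes the form of $\M$ as the sum of the forms of $\M\setminus e$ and $\M/e$, evaluated at vectors depending on a free parameter $s$, minus a multiple of $s^2$. One value of $s$ makes both vectors orthogonal to $\gamma$, and this already gives log-concavity by induction. Keeping the term in $s^2$ gives Theorem \ref{thm:index}.

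Other routes to the degree-one Hodge--Riemann relations for Bergman fans, based on Lorentzian polynomials, appear in \cite{BES,BL}. The results of \cite{DLM} also come from sharpening a Hodge index inequality, in their case by means of exceptional curves in the Chow ring of \cite{AHK}. Our proofs rely on none of these works.

\section{The conormal form of a matroid}\label{sec:form}

Here and in Section \ref{sec:index}, matroids may have loops and ground sets may be empty. An element is \emph{ordinary} if it is neither a loop nor a coloop.

\subsection{The beta invariant}

Put $\tau_\M(q)=T_\M(q,0)$. This polynomial is $1$ for the empty matroid, and
\[
\tau_\M=\begin{cases}0&\text{if $e$ is a loop,}\\ q\,\tau_{\M/e}&\text{if $e$ is a coloop,}\\ \tau_{\M\setminus e}+\tau_{\M/e}&\text{if $e$ is ordinary.}\end{cases}
\]
For every integer $k$, let $h_k(\M)$ be the coefficient of $q^{r-k}$ in $\tau_\M$. Let $\beta_\M$ and $\eta_\M$ be the coefficients of $q$ and $q^2$. We use the following standard facts \cite{Crapo,BO,Bjorner}.
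\begin{itemize}\itemsep 3pt
\item The polynomial $\tau_\M$ has nonnegative coefficients and is multiplicative on direct sums.
\item If $\M$ is loopless with $m$ connected components, then $h_0=1$, and $h_k>0$ exactly for $0\le k\le r-m$.
\end{itemize}
Thus $\beta_\M>0$ if and only if $\M$ is nonempty, loopless, and connected. In particular, $\beta_\M=0$ when $\M$ has a coloop and at least two elements.

For $S\subseteq T\subseteq E$, write $\M[S,T]$ for the minor $(\M|T)/S$, and write $\tau[S,T]$, $\beta[S,T]$, $\eta[S,T]$ for its invariants.

\subsection{The definition of the form}

Let $U_E$ be the space of real functions $u$ on the subsets of $E$ with $u(\varnothing)=0$. We need three kinds of such functions:
\begin{itemize}\itemsep 3pt
\item for nonempty $S\subseteq E$, the function $x_S$ that is $1$ at $S$ and $0$ elsewhere;
\item for $e\in E$, the function $\gamma_e=\sum_{S\ni e}x_S$;
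\item the function $\one=\sum_{S\neq\varnothing}x_S$.
\end{itemize}
Adjoin two formal vectors to obtain
\[
V_E=U_E\oplus\R\gamma\oplus\R\delta,
\]
and let $t(\xi)$ be the coefficient of $\delta$ in $\xi$. For $u,v\in U_E$, set
\begin{align*}
\Lambda_\M(u)&=\sum_{S}\beta[\varnothing,S]\,\tau[S,E]\,u(S),\\
\Omega_\M(u,v)&=\sum_{S\subsetneq T}\beta[\varnothing,S]\,\beta[S,T]\,\tau[T,E]\,\big(u(S)v(T)+u(T)v(S)-u(S)v(S)\big)\\
&\qquad-\sum_T\eta[\varnothing,T]\,\tau[T,E]\,u(T)v(T),
\end{align*}
where $S$ and $T$ run over the nonempty subsets of $E$.

\begin{definition}
The \emph{conormal form} of $\M$ is the symmetric bilinear form $\pair{\,,}_\M$ on $V_E$, with values in $\R[q,q^{-1}]$, determined by
\[
\pair{u,v}_\M=\Omega_\M(u,v)+q^{-1}\Lambda_\M(uv),\qquad \pair{\delta,u}_\M=\Lambda_\M(u),\qquad \pair{\delta,\delta}_\M=\tau_\M
\]
for $u,v\in U_E$, and by $\pair{\gamma,\xi}_\M=q^{-1}\pair{\delta,\xi}_\M$ for all $\xi\in V_E$. Here $uv$ is the pointwise product. The real form $Q_k$ is the coefficient of $q^{r-k-1}$ in $\pair{\,,}_\M$.
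\end{definition}

If $\M$ has a loop, every term vanishes, and the form is zero. If $S$ is not a flat, then $x_S$ lies in the radical: an element of $\cl(S)-S$ is a loop of $\M[S,E]$, and for each $T\supseteq S$ it is a loop of $\M[S,T]$ or of $\M[T,E]$. Finally, $\beta$ vanishes in rank $0$ and $\eta$ vanishes in ranks $0$ and $1$, so
\begin{equation}\label{eq:degree}
\deg\pair{\delta,\xi}_\M\le r-1\quad\text{and}\quad\deg\pair{\xi,\xi}_\M\le r-2\qquad\text{whenever $t(\xi)=0$.}
\end{equation}

\begin{example}
Let $\M$ be the triangle $U_{2,3}$, with $\tau_\M=q^2+q$. For $\xi=u+a\gamma+t\delta$, put $p=a+t+\sum_{e}u(\{e\})$ and $w=a+u(E)$. Then $Q_1(\xi,\gamma)=p$ and $Q_1(\xi,\xi)=2pw-w^2$, in agreement with Theorem \ref{thm:index}.
\end{example}

\subsection{Deletion and contraction}

For $e\in E$, define $\pi_e^*\colon V_{E-e}\to V_E$ by
\[
(\pi_e^*u)(S)=u(S-e),\qquad \pi_e^*\gamma=\gamma,\qquad\pi_e^*\delta=\delta.
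\]
We write $\pi^*$ when $e$ is understood.

\begin{proposition}\label{prop:dc}
For all $\xi,\zeta\in V_{E-e}$,
\[
\pair{\pi^*\xi,\pi^*\zeta}_\M=\begin{cases}\pair{\xi,\zeta}_{\M\setminus e}+\pair{\xi,\zeta}_{\M/e}&\text{if $e$ is ordinary,}\\ q\,\pair{\xi,\zeta}_{\M/e}&\text{if $e$ is a coloop.}\end{cases}
\]
\end{proposition}

\begin{proof}
It suffices to prove the corresponding formulas for $\Lambda_\M(\pi^*u)$ and $\Omega_\M(\pi^*u,\pi^*v)$. The sum defining $\Lambda$ and the first sum defining $\Omega$ run over chains
\[
\varnothing=S_0\subsetneq S_1\subsetneq\dots\subsetneq S_j\subseteq S_{j+1}=E,
\]
with $j=1$ and $j=2$ respectively. Call $\M[S_{i-1},S_i]$ the $i$-th \emph{step}. The \emph{weight} of a chain is the product of $\beta$ over its first $j$ steps and $\tau$ of its last step.

Fix such a chain in $E-e$. For $1\le i\le j+1$, its $i$-th \emph{lift} is the chain in $E$ obtained by adding $e$ to $S_i,\dots,S_{j+1}$. Suppose that $e$ is ordinary, and let $i_0\ge 1$ be the least index with $e\in\cl(S_{i_0})$.
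\begin{itemize}\itemsep 3pt
\item If $i>i_0$, then $e$ is a loop of the $i$-th step of the $i$-th lift, and the weight is zero.
\item If $i<i_0$, then $e$ is a coloop of that step, which has at least two elements. The weight is again zero.
\item If $i=i_0$, then $e$ is ordinary in that step. Every other step coincides with the corresponding step of the given chain, both in $\M\setminus e$ and in $\M/e$. This holds for the earlier steps because $e\notin\cl(S_{i-1})$, and for the later steps because $e\in\cl(S_i)$.
\end{itemize}
So the weights of the lifts add up to the weight of the given chain in $\M\setminus e$ plus its weight in $\M/e$. If $e$ is a coloop of $\M$, only the last lift contributes, and its weight is $q$ times the weight in $\M/e$.

A chain in $E$ that is not a lift has $S_1=\{e\}$, or has $j=2$ and $S_2=S_1\cup e$ with $e\notin S_1$. Chains of the first kind contribute nothing, since $\pi^*u$ and $\pi^*v$ vanish at $\{e\}$. This proves the formula for $\Lambda$. Chains of the second kind contribute to $\Omega$ the sum
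\begin{equation}\label{eq:extra}
\sum_{\varnothing\neq S\subseteq E-e,\ e\notin\cl(S)}\beta[\varnothing,S]\,\tau[S\cup e,E]\,u(S)v(S).
\end{equation}
The second sum defining $\Omega$ is treated like $\Lambda$, with one difference. When $e\notin\cl(S)$, the lift $T=S\cup e$ need not have weight zero, because $\eta[\varnothing,S\cup e]=\beta[\varnothing,S]$. These lifts cancel \eqref{eq:extra} exactly.
\end{proof}

\begin{lemma}\label{lem:linear}
The following hold for every matroid $\M$.
\begin{enumerate}\itemsep 5pt
\item For $e\in E$, we have $\Lambda_\M(\gamma_e)=q^{-1}\tau_\M$.
\item For $e\in T\subseteq E$, we have $\eta[\varnothing,T]=\sum_{e\in S\subsetneq T}\beta[\varnothing,S]\,\beta[S,T]$.
\item For $e\in E$, the vector $\gamma-\gamma_e$ lies in the radical of the conormal form.
\item We have $\Lambda_\M(\one)=r\,\tau_\M-(q-1)\,\frac{d}{dq}\tau_\M$.\footnote{This identity can also be obtained by differentiating Kung's multiplication formula for characteristic polynomials \cite{Kung}.}
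\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\M$ is loopless in (1), (3), and (4). Statement (1) is clear if $E=\{e\}$. Otherwise $\gamma_e=\pi_f^*\gamma_e$ for any $f\neq e$, and (1) follows by induction from Proposition \ref{prop:dc}. Statement (2) is the coefficient of $q$ in (1) for $\M|T$.

For (3), we have $\pair{\gamma_e,\delta}=\pair{\gamma,\delta}$ by (1), and hence $\pair{\gamma_e,\gamma}=\pair{\gamma,\gamma}$. For $v\in U_E$, the terms of $\Omega_\M(\gamma_e,v)$ involving $v(T)$ cancel by (2), leaving
\[
\Omega_\M(\gamma_e,v)=\sum_S\beta[\varnothing,S]\,v(S)\sum_{T\supsetneq S}\beta[S,T]\,\tau[T,E]\,\big(\gamma_e(T)-\gamma_e(S)\big).
\]
The inner sum is zero if $e\in S$. If $e\notin S$, it is $q^{-1}\tau[S,E]$ by (1) for $\M/S$. Adding $q^{-1}\Lambda_\M(\gamma_ev)$ gives $\pair{\gamma_e,v}=q^{-1}\Lambda_\M(v)=\pair{\gamma,v}$.

For (4), note that $\one=\pi_e^*\one+x_{\{e\}}$ and $\Lambda_\M(x_{\{e\}})=\tau_{\M/e}$. By Proposition \ref{prop:dc},
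\[
\Lambda_\M(\one)=\tau_{\M/e}+\begin{cases}\Lambda_{\M\setminus e}(\one)+\Lambda_{\M/e}(\one)&\text{if $e$ is ordinary,}\\ q\,\Lambda_{\M/e}(\one)&\text{if $e$ is a coloop.}\end{cases}
\]
The right-hand side of (4) obeys the same recursion, and both sides vanish when $E$ is empty.
\end{proof}

\subsection{The gluing identity}

Let $e$ be an element that is not a loop. Define $\chi_e\in U_{E-e}$ by $\chi_e(S)=1$ if $e\in\cl_\M(S)$ and $\chi_e(S)=0$ otherwise, and put
\[
\lambda=\gamma-\chi_e,\qquad \sigma=\delta-\lambda .
\]
These are vectors of $V_{E-e}$ with $t(\lambda)=0$ and $t(\sigma)=1$. We first show that the part of $V_E$ not seen by $\pi^*$ is negative semidefinite.

\begin{lemma}\label{lem:exceptional}
There is a subspace $W\subseteq\ker t$ of $V_E$ with the following properties.
\begin{enumerate}\itemsep 5pt
\item $W$ is orthogonal to $\pi^*V_{E-e}$.
\item For $\nu\in W$, every coefficient of $\pair{\nu,\nu}_\M$ is nonpositive.
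\item $\pi^*\lambda-x_{\{e\}}\in W$, and $V_E=\pi^*V_{E-e}+W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each nonempty $S\subseteq E-e$, let $y_S=x_S$ if $e\in\cl(S)$, and let $y_S=x_{S\cup e}$ otherwise. Let $W$ be spanned by $\gamma-\gamma_e$ and the $y_S$. The vector $\gamma-\gamma_e$ and the $y_S$ with $e\in\cl(S)$ lie in the radical.

Suppose $e\notin\cl(S)$, and put $G=S\cup e$. Since $e$ is a coloop of $\M|G$, we have $\beta[\varnothing,G]=0$, so $x_G$ is orthogonal to $\delta$ and $\gamma$. The product $\beta[\varnothing,F]\beta[F,G]$ can be nonzero only for $F=\{e\}$ and $F=S$. In both cases it equals $\beta[\varnothing,S]$, and so does $\eta[\varnothing,G]$. Therefore
\[
\pair{x_G,u}_\M=\beta[\varnothing,S]\,\tau[G,E]\,\big(u(\{e\})+u(S)-u(G)\big)\qquad\text{for all $u\in U_E$.}
\]
This vanishes when $u$ is in the image of $\pi^*$, proving (1). It also shows that the $y_S$ are pairwise orthogonal and have coefficientwise nonpositive squares, proving (2).

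For (3), we have
\[
\gamma_e-\pi^*\chi_e=x_{\{e\}}+\sum_{S:\,e\notin\cl(S)}y_S-\sum_{S:\,e\in\cl(S)}y_S,
\]
so $\pi^*\lambda-x_{\{e\}}\in W$. For nonempty $S\subseteq E-e$, we have $\pi^*x_S=x_S+x_{S\cup e}$, and one of the two summands is $y_S$. Hence $\pi^*V_{E-e}+W$ contains a basis of $V_E$.
\end{proof}

When $e$ is ordinary, define
\[
K_{\M,e}=\pair{\lambda,\delta}_{\M\setminus e}=q^{-1}\tau_{\M\setminus e}-\Lambda_{\M\setminus e}(\chi_e).
\]

\begin{proposition}[Gluing identity]\label{prop:glue}
Let $e$ be ordinary. For all $\xi\in V_{E-e}$ and $s\in\R$,
\begin{gather}
\pair{\lambda,\xi}_{\M\setminus e}=\pair{\sigma,\xi}_{\M/e},\label{eq:adjunction}\\
\pair{\pi^*\xi,\pi^*\xi}_\M=\pair{\xi-s\lambda,\,\xi-s\lambda}_{\M\setminus e}+\pair{\xi+s\sigma,\,\xi+s\sigma}_{\M/e}-s^2K_{\M,e}.\label{eq:glue}
\end{gather}
\end{proposition}

\begin{proof}
Directly from the definitions, $\Lambda_\M(x_{\{e\}})=\tau_{\M/e}$, and for $u\in U_{E-e}$,
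\[
\pair{x_{\{e\}},\pi^*u}_\M=\sum_{T\supsetneq\{e\}}\beta[\{e\},T]\,\tau[T,E]\,u(T-e)=\Lambda_{\M/e}(u).
\]
Thus $\pair{x_{\{e\}},\pi^*\xi}_\M=\pair{\delta,\xi}_{\M/e}$ for all $\xi$. By Proposition \ref{prop:dc} and Lemma \ref{lem:exceptional},
\[
\pair{\lambda,\xi}_{\M\setminus e}+\pair{\lambda,\xi}_{\M/e}=\pair{\pi^*\lambda,\pi^*\xi}_\M=\pair{x_{\{e\}},\pi^*\xi}_\M=\pair{\delta,\xi}_{\M/e},
\]
which is \eqref{eq:adjunction}. Now expand the right-hand side of \eqref{eq:glue} in powers of $s$. The constant term is the left-hand side, by Proposition \ref{prop:dc}. The linear term vanishes by \eqref{eq:adjunction}. The quadratic term vanishes because, again by \eqref{eq:adjunction},
\[
\pair{\lambda,\lambda}_{\M\setminus e}+\pair{\sigma,\sigma}_{\M/e}=\pair{\sigma,\lambda+\sigma}_{\M/e}=\pair{\sigma,\delta}_{\M/e}=K_{\M,e}.\qedhere
\]
\end{proof}

Taking $\xi=\delta$ in \eqref{eq:adjunction} gives a second formula for $K_{\M,e}$:
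\begin{equation}\label{eq:K}
K_{\M,e}=(1-q^{-1})\,\tau_{\M/e}+\Lambda_{\M/e}(\chi_e).
\end{equation}

\begin{lemma}\label{lem:K}
If $e$ is ordinary, then $K_{\M,e}$ has nonnegative coefficients. If $\M/e$ is also loopless, the coefficient of $q^{r-1}$ is $1$.
\end{lemma}

\begin{proof}
The second statement follows from \eqref{eq:K} and \eqref{eq:degree}, as $\M/e$ has rank $r-1$. We prove the first by induction on $|E|$. If $\M/e$ has a loop, then $K_{\M,e}=0$ by \eqref{eq:K}. So assume that $\M/e$ is loopless. Then $\M$ is loopless and $\chi_e$ vanishes on singletons. If every element of $\M\setminus e$ is a coloop, then $\Lambda_{\M\setminus e}(\chi_e)=0$ and we are done.

Otherwise choose an ordinary element $f$ of $\M\setminus e$. Then $e$ is ordinary in both $\M\setminus f$ and $\M/f$. Let $\chi$ be the restriction of $\chi_e$ to subsets of $E-e-f$. If $f\in S\subseteq E-e$ and $\beta[\varnothing,S]\neq0$, then $S=\{f\}$ or $f\in\cl(S-f)$, and in both cases $\chi_e(S)=\chi(S-f)$. Hence
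\[
\Lambda_{\M\setminus e}(\chi_e)=\Lambda_{\M\setminus e}(\pi_f^*\chi)=\Lambda_{\M\setminus e\setminus f}(\chi)+\Lambda_{\M\setminus e/f}(\chi).
\]
The function $\chi$ equals the function $\chi_e$ of $\M\setminus f$, and it is pointwise at most the function $\chi_e$ of $\M/f$. Therefore $K_{\M,e}\ge K_{\M\setminus f,e}+K_{\M/f,e}$ coefficientwise.
\end{proof}

\section{The index theorem}\label{sec:index}

\subsection{Perturbed forms}

The induction requires division by a coefficient of $K_{\M,e}$, which might be zero. A perturbation avoids this. For $0\le\epsilon\le1$ and a Laurent polynomial $P=\sum_j P_jq^j$, put
\[
[P]_j=P_j+\epsilon P_{j+1}+\epsilon^2P_{j+2}+\cdots,
\]
so that $[q^{-1}P]_j=[P]_{j+1}$. For a matroid $\M$ of rank $r$, define
\[
Q_{\M,k}(\xi,\zeta)=\big[\pair{\xi,\zeta}_\M\big]_{r-k-1},\qquad a_k(\M)=[\tau_\M]_{r-k},\qquad g_k(\M)=a_{k+1}(\M)-a_k(\M).
\]
The values of $Q_{\M,k}$ at $(\gamma,\gamma)$, $(\gamma,\delta)$, $(\delta,\delta)$ are $a_{k-1}$, $a_k$, $a_{k+1}$. Everything is polynomial in $\epsilon$, and at $\epsilon=0$ we recover $Q_k$ and $h_k$. By \eqref{eq:degree}, a loopless matroid satisfies
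\begin{equation}\label{eq:zero}
Q_{\M,0}(\xi,\gamma)=t(\xi),\qquad\text{and}\qquad Q_{\M,0}(\xi,\xi)=0\ \text{ if $t(\xi)=0$.}
\end{equation}

\begin{proposition}\label{prop:perturbed}
Let $0<\epsilon\le1$ and $k\ge1$. For every matroid $\M$ and every $\xi\in V_E$ with $Q_{\M,k}(\xi,\gamma)=0$,
\[
-Q_{\M,k}(\xi,\xi)\ \ge\ \frac{g_k(\M)^+}{k}\,t(\xi)^2.
\]
\end{proposition}

\subsection{The inductive step}

Suppose that $e$ is ordinary and $\M/e$ is loopless. For $k\ge1$, put
\[
A=g_{k-1}(\M/e),\qquad \kappa=[K_{\M,e}]_{r-k-1},\qquad \kappa'=[K_{\M,e}]_{r-k}.
\]
Lemma \ref{lem:K} gives $\kappa\ge0$ and $\kappa'\ge\epsilon^{k-1}$. By \eqref{eq:K},
\begin{equation}\label{eq:kappa}
\kappa=A+\big[\Lambda_{\M/e}(\chi_e)\big]_{r-k-1}\ \ge\ A,\qquad\text{and hence}\qquad\kappa\ge A^+.
\end{equation}
We state the inductive step with its error terms, because they govern the cases of equality.

\begin{lemma}\label{lem:step}
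In this situation, let $0<\epsilon\le 1$, and assume that Proposition \ref{prop:perturbed} holds for $\M\setminus e$ and $\M/e$. Let $\xi\in V_{E-e}$ satisfy $Q_{\M,k}(\pi^*\xi,\gamma)=0$, and put
\[
t=t(\xi),\qquad s=-Q_{\M/e,k-1}(\xi,\gamma)/\kappa'.
\]
If $k\ge2$, then
\[
-Q_{\M,k}(\pi^*\xi,\pi^*\xi)\ \ge\ \frac{g_k(\M)^+}{k}\,t^2+(\kappa-A^+)\,s^2+\frac{A^+}{k(k-1)}\,(t+ks)^2.
\]
If $k=1$, then $s=-t$, and the inequality holds with the last term omitted.
\end{lemma}

\begin{proof}
Write $Q=Q_{\M,k}$, $Q'=Q_{\M\setminus e,k}$, and $Q''=Q_{\M/e,k-1}$. All three come from conormal forms by the same operation $[\ \cdot\ ]_{r-k-1}$. Put $\xi'=\xi-s\lambda$ and $\xi''=\xi+s\sigma$, so that $t(\xi')=t$ and $t(\xi'')=t+s$. By \eqref{eq:adjunction}, we have $Q'(\lambda,\gamma)=Q''(\sigma,\gamma)=\kappa'$. The choice of $s$ and Proposition \ref{prop:dc} then give
\[
Q''(\xi'',\gamma)=0,\qquad Q'(\xi',\gamma)=Q'(\xi,\gamma)+Q''(\xi,\gamma)=Q(\pi^*\xi,\gamma)=0.
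\]
The gluing identity \eqref{eq:glue} reads
\[
-Q(\pi^*\xi,\pi^*\xi)=-Q'(\xi',\xi')-Q''(\xi'',\xi'')+\kappa s^2 .
\]
Let $B=g_k(\M\setminus e)$. Since $g_k(\M)=A+B$, we have $A^++B^+\ge g_k(\M)^+$.

If $k\ge2$, the hypothesis bounds the right-hand side from below by
\[
\frac{B^+}{k}\,t^2+\frac{A^+}{k-1}\,(t+s)^2+\kappa s^2,
\]
and the claim follows from the identity
\[
\frac{(t+s)^2}{k-1}+s^2=\frac{t^2}{k}+\frac{(t+ks)^2}{k(k-1)} .
\]
If $k=1$, then \eqref{eq:zero} gives $t+s=0$ and $Q''(\xi'',\xi'')=0$. The right-hand side is then at least $B^+t^2+\kappa s^2=(A^++B^+)t^2+(\kappa-A^+)s^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:perturbed}]
We use induction on $|E|$, for all $k\geq 1$ at once. If $\M$ has a loop, both sides vanish. If $E$ is empty, then $a_k=\epsilon^k$ and $g_k\le0$. For $\xi=a\gamma+t\delta$, we then have $Q_{\M,k}(\xi,\gamma)=\epsilon^{k-1}(a+\epsilon t)$ and $Q_{\M,k}(\xi,\xi)=\epsilon^{k-1}(a+\epsilon t)^2$, so the claim holds.

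Otherwise choose $e\in E$, and write $\xi=\pi^*\zeta+\nu$ with $\nu\in W$, as in Lemma \ref{lem:exceptional}. Replacing $\xi$ by $\pi^*\zeta$ preserves $t(\xi)$ and $Q_{\M,k}(\xi,\gamma)$, and does not decrease $Q_{\M,k}(\xi,\xi)$. So we may assume $\xi=\pi^*\zeta$.

If $e$ is a coloop, or if $\M/e$ has a loop, then Proposition \ref{prop:dc} shows that $\pi^*$ carries $Q_{\M\setminus e,k}$ to $Q_{\M,k}$ and that $g_k(\M)=g_k(\M\setminus e)$. The inductive hypothesis applies. In the remaining case, the claim follows from Lemma \ref{lem:step} and \eqref{eq:kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Apply Proposition \ref{prop:perturbed} to $\xi-a_{k-1}^{-1}\,Q_{\M,k}(\xi,\gamma)\,\gamma$. Since $a_{k-1}$ tends to $h_{k-1}>0$, this vector tends to $\xi$ as $\epsilon\to0$.
\end{proof}

\section{Proofs of the main results}

From now on $\M$ is loopless. Comparing coefficients in Lemma \ref{lem:linear}(4), we find for $j\geq 1$ with $h_{j-1}>0$ that
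\begin{equation}\label{eq:one}
\text{the coefficient of $q^{r-j}$ in $\Lambda_\M(\one)$ is}\quad jh_j+(r-j+1)h_{j-1}=(r+c_j)\,h_{j-1}.
\end{equation}

\subsection{The inequalities}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $h_k=0$, then $h_{k+1}=0$ and there is nothing to prove. So let $h_k>0$, and hence $h_{k-1}>0$. The vector
\[
\xi=\delta-\theta\gamma,\qquad\theta=h_k/h_{k-1},
\]
satisfies $Q_k(\xi,\gamma)=0$ and $Q_k(\xi,\xi)=-D_k/h_{k-1}$. Theorem \ref{thm:index} gives
\[
kD_k\ \ge\ h_{k-1}(h_{k+1}-h_k)^+ .
\]
This proves (1), and it shows that $D_k\ge0$ in all cases.

For (2), suppose $h_{k+1}\le h_k$. If $h_{k-1}\le h_k$, then $D_k\ge h_k(h_k-h_{k+1})\ge(h_k-h_{k+1})^2$. So assume $h_{k-1}>h_k$, and put $\mu=r+c_k$, so that $0\le\mu\le r+1$. By \eqref{eq:one},
\[
Q_k(\one,\gamma)=\mu\,h_{k-1},\qquad Q_k(\one,\delta)=(r+c_{k+1})\,h_k.
\]
Lemma \ref{lem:linear}(2) shows that $\Omega_\M(\one,\one)$ has nonnegative coefficients, so $Q_k(\one,\one)\ge Q_k(\one,\gamma)$. The vector $\zeta=\one-\mu\gamma$ is therefore orthogonal to $\gamma$ and satisfies
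\[
-Q_k(\zeta,\zeta)\le\mu(\mu-1)\,h_{k-1}\le r(r+1)\,h_{k-1}.
\]
Moreover, by \eqref{eq:cdiff},
\[
-Q_k(\xi,\zeta)=(c_k-c_{k+1})\,h_k\ \ge\ h_k-h_{k+1}\ \ge\ 0 .
\]
The form $-Q_k$ is positive semidefinite on $\gamma^\perp$, and the Cauchy--Schwarz inequality gives $(h_k-h_{k+1})^2\le r(r+1)D_k$.

For the independence complex, apply (1) and (2) to the free coextension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:f}]
Let $h_j$ and $c_j$ refer to the complex under consideration. Inverting \eqref{eq:fh} gives $\sum_kf_kz^k=\sum_jh_jz^j(1+z)^{r-j}$. Apply the operator $(1+z)\frac{d}{dz}$ and compare the coefficients of $z^k$. With $w_{k,j}=h_j\binom{r-j}{k-j}$, we obtain
\[
f_k=\sum_jw_{k,j},\qquad (k+1)f_{k+1}+kf_k=\sum_j(r+c_{j+1})\,w_{k,j},
\]
where the sums are over $j\le k$ with $h_j>0$. Thus $(k+1)f_{k+1}/f_k+k$ is a weighted average of the nonincreasing sequence $r+c_{j+1}$. The ratio $w_{k-1,j}/w_{k,j}=(k-j)/(r-k+1)$ decreases with $j$, so this average for $k$ is at most the one for $k-1$. This is the first assertion.

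The number $y=kf_k/f_{k-1}$ is at most $n-k+1$, since a face with $k-1$ elements lies in at most $n-k+1$ faces with $k$ elements. Hence $y-1\le y\,(n-k)/(n-k+1)$, which gives the second assertion.
\end{proof}

\subsection{The cases of equality}

The function $\sum_e\gamma_e-\one$ takes the value $|S|-1$ on each nonempty set $S$. By Lemma \ref{lem:linear}(1) and \eqref{eq:one}, for $j\geq 1$ with $h_{j-1}>0$,
\begin{equation}\label{eq:defect}
(n-r-c_j)\,h_{j-1}=\sum_{|S|\ge2}(|S|-1)\,\beta[\varnothing,S]\,h_{j-\rk S}(\M/S).
\end{equation}
We also need the dual form of a result of Murty \cite{Murty}, whose short proof we include.

\begin{lemma}\label{lem:murty}
A simple connected matroid $\N$ on a set $G$ with $|G|\ge2$ has an element $e$ such that $\N/e$ is connected.
\end{lemma}

\begin{proof}
Suppose not. Choose $e$ and a component $P$ of $\N/e$ with $|P|$ as small as possible. Every component $L$ of $\N/e$ spans $e$ in $\N$, since otherwise $L$ would be a separator of $\N$. Thus $\beta_{\N|(L\cup e)}\ge\beta_{(\N/e)|L}>0$, and $\N|(L\cup e)$ is connected. It follows that $\N|(G-P)$ is connected. Let $f\in P$. As $P$ is a separator of the loopless matroid $\N/e$, we have $f\notin\cl_\N(G-P)$. So $G-P$ lies in one component of $\N/f$, and any other component lies in $P-f$. This contradicts the choice of $P$.
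\end{proof}

\begin{lemma}\label{lem:descent}
Let $\M$ be simple, with $k\ge1$ and $h_k>0$. Suppose that
\[
kD_k=h_{k-1}(h_{k+1}-h_k)^+
\]
and that $\M$ has a circuit with at most $k+2$ elements. Then:
\begin{enumerate}\itemsep 5pt
\item no circuit has exactly $k+2$ elements;
\item $k\ge2$ and $h_{k-1}=h_k=h_{k+1}$;
\item some ordinary element $e$ satisfies $h_{k-2}(\M/e)=h_{k-1}(\M/e)=h_k(\M/e)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Theorem \ref{thm:main}(2) rules out $h_{k+1}<h_k$. Hence $h_{k+1}\ge h_k$, and $\theta=h_k/h_{k-1}\ge1$ by log-concavity. By Theorem \ref{thm:index}, the quadratic form $Q_k+\frac1k(h_{k+1}-h_k)\,t^2$ is negative semidefinite on $\gamma^\perp$. By hypothesis it vanishes at $\xi=\delta-\theta\gamma$. So, for this form, $\xi$ is orthogonal to $\gamma^\perp$ as well as to $\gamma$, and hence to all of $V_E$. Pairing $\xi$ with $x_F$ gives
\begin{equation}\label{eq:radical}
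h_{k+1-\rk F}(\M/F)=\theta\,h_{k-\rk F}(\M/F)\qquad\text{whenever $\beta[\varnothing,F]>0$.}
\end{equation}
If $F$ were the closure of a circuit with $k+2$ elements, this would read $1=0$. This proves (1).

By assumption there is a circuit with $j+1$ elements for some $2\le j\le k+1$. Its closure contributes a positive term to \eqref{eq:defect}, so $c_j<n-r$, and $c_{k+1}<n-r$ by \eqref{eq:mono}. Applying \eqref{eq:defect} again, we find a set $G$ with $|G|\ge2$ such that $\M|G$ is connected and $h_{k+1-\rk G}(\M/G)>0$. By Lemma \ref{lem:murty}, there is $e\in G$ with
\[
b:=\beta[\{e\},G]\ h_{k+1-\rk G}(\M/G)>0 .
\]
The element $e$ is ordinary, and $\M/e$ is loopless.

The set $G-e$ contributes $b$ to the coefficient of $q^{r-k-1}$ in $\Lambda_{\M/e}(\chi_e)$. It contributes the same to $\Lambda_{\M/e}(\gamma_f)=q^{-1}\tau_{\M/e}$, for $f\in G-e$. So at $\epsilon=0$, using \eqref{eq:kappa} and \eqref{eq:radical} with $F=\{e\}$, we have
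\[
\kappa\ge A+b,\qquad h_{k-1}(\M/e)\ge b,\qquad A=(\theta-1)\,h_{k-1}(\M/e)\ge0 .
\]

Now apply Lemma \ref{lem:step} to $\xi_\epsilon=\delta-(a_k/a_{k-1})\gamma$, for which $t=1$, and let $\epsilon\to0$. By hypothesis, the left-hand side and the first term on the right have the same limit. The other terms are nonnegative, so each tends to zero. Since $\kappa-A^+$ has a positive limit, $s$ tends to $0$.

This excludes $k=1$, where $s=-1$. The last term then gives $A=0$ at $\epsilon=0$. Hence $\theta=1$ and $h_k(\M/e)=h_{k-1}(\M/e)>0$, and log-concavity gives $h_{k+1}=h_k$. Finally,
\[
h_{k-1}(\M/e)-h_{k-2}(\M/e)=\lim_{\epsilon\to0}Q_{\M/e,k-1}(\xi_\epsilon,\gamma)=-\lim_{\epsilon\to0}s\kappa'=0.\qedhere
\]
\end{proof}

For the last proof we use the following consequence of \eqref{eq:fh}. Suppose that two pure complexes have facets with $\rho$ and $\rho+d$ elements, and have the same faces with at most $j$ elements. Then their $h$-polynomials $H$ and $\widehat H$ satisfy
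\begin{equation}\label{eq:congruence}
H(z)\equiv(1-z)^{-d}\,\widehat H(z)\pmod{z^{j+1}}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:equality}]
We begin with (2). Suppose every circuit has at least $k+3$ elements. Then every connected set with at least two elements has rank at least $k+2$. So \eqref{eq:defect} gives $c_k=c_{k+1}=n-r$, and equality holds by \eqref{eq:cdiff}. The converse follows from Lemma \ref{lem:descent}(2).

In (1), the equivalence of (a) and (b) follows from Theorem \ref{thm:main}. To compare (b) and (c), put
\[
\widehat\M=\M|E_1\oplus\dots\oplus\M|E_m,\qquad d=\rk E_1+\dots+\rk E_m-r\ \ge0 .
\]
The matroid $\widehat\M$ has $m$ components, and it has the same circuits with at most $k+2$ elements as $\M$. By \eqref{eq:congruence},
\[
H_\M(z)\equiv(1-z)^{-d}H_{\widehat\M}(z)\pmod{z^{k+2}}.
\]
If $d\ge2$, then $h_k>h_{k-1}$, so (b) and (c) both fail. If $d=1$, then (b) holds if and only if $h_k(\widehat\M)=0$, that is, if and only if $r+1-m<k$.

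It remains to prove that (b) implies $d\ge1$, which we do by induction on $k$. Simplification changes neither the $h$-vector nor the ranks of the blocks, so the inductive hypothesis applies to all loopless matroids. Suppose that (b) holds and $d=0$, so that $\M=\widehat\M$. Since $h_k>0$, the matroid $\M$ has a circuit, and this circuit lies in a block. Hence $\M$ has a circuit with at most $k+2$ elements, and Lemma \ref{lem:descent} applies. In particular $k\ge2$, which settles the case $k=1$.

Let $e$ be the element given by Lemma \ref{lem:descent}(3), say $e\in E_1$, and put $\N=\M|E_1$. No circuit has exactly $k+2$ elements, so the $(k-1)$-blocks of $\M/e$ are $E_2,\dots,E_m$ together with the $(k-1)$-blocks $P_1,\dots,P_l$ of $\N/e$. The inductive hypothesis for $\M/e$ gives
\[
d':=\sum_j\rk_{\N/e}P_j-\rk(\N/e)\ \ge1 .
\]
Put $\N_j=\N|(P_j\cup e)$. We make three observations.

\smallskip\noindent
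(i) \emph{Let $C$ be a circuit of $\N$ with $|C|\le k+1$ that lies in no $P_j\cup e$. Then $e\notin C$, and for each $P_j$ meeting $C$ there is a circuit $C_j\cup e$ of $\N$ with $C_j\subseteq C\cap P_j$.} If $e$ were in $C$, then $C-e$ would be a circuit of $\N/e$ and would lie in one block. So $e\notin C$, and $C$ is a union of circuits of $\N/e$. Each of them lies in one block and is thus a proper subset of $C$. It is therefore independent in $\N$, and its union with $e$ is a circuit of $\N$.

\smallskip\noindent
(ii) \emph{Each $\N_j$ is connected.} Since $E_1$ is a single $k$-block, some circuit of $\N$ with at most $k+1$ elements meets $P_j$ without lying in $P_j$. Either this circuit lies in $P_j\cup e$, or (i) applies. In both cases $e\in\cl(P_j)$. Hence $\beta_{\N_j}\ge\beta_{(\N/e)|P_j}>0$.

\smallskip\noindent
(iii) \emph{Order $E_1$ with $e$ first. A set $I\subseteq E_1-e$ with $|I|\le k$ contains a broken circuit of $\N$ if and only if some $I\cap P_j$ contains a broken circuit of $\N_j$.} One direction is clear. For the other, let $C-\min C\subseteq I$, where $C$ is a circuit that lies in no $P_j\cup e$. Choose a block $P_j$ that meets $C$ and does not contain $\min C$. The set $C_j$ from (i) is a broken circuit of $\N_j$ contained in $I\cap P_j$.

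\smallskip
The complexes $\BC(\N)$ and $\BC(\N_j)$ are cones with apex $e$, and removing the apex does not change their $h$-polynomials. By (iii), the base of $\BC(\N)$ and the join of the bases of the $\BC(\N_j)$ have the same faces with at most $k$ elements. Their facets have $\rk\N-1$ and $\rk\N-1+d'$ elements. Applying \eqref{eq:congruence} and multiplying by the $h$-polynomials of the other blocks, we get
\[
H_\M(z)\equiv(1-z)^{-d'}R(z)\pmod{z^{k+1}},\qquad R=\prod_jH_{\N_j}\prod_{i\ge2}H_{\M|E_i}.
\]
By (ii), the polynomial $R$ has degree $\deg H_\M+d'>k$, and all of its coefficients up to that degree are positive. Since $d'\ge1$, it follows that $h_k>h_{k-1}$. This contradicts (b).
\end{proof}

\end{document}
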